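\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title{The Exact Power of Interpolation Mechanisms\\ for Combinatorial Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An interpolation mechanism runs a short non-truthful protocol, and then a truthful auction chosen by that protocol. Braverman, Mao and Weinberg introduced this model and asked whether logarithmically many non-truthful bits per bidder can give a constant price of anarchy. Their lower bounds apply only to restricted classes of second phases.

We determine the optimal trade-off for XOS bidders and universally truthful second phases. With $n$ bidders, $m$ items and $B$ first-phase bits in total, the best price of anarchy and the best price of stability are both $\Theta(\min\{n,\log\log(4+m/B)\})$. The upper bound uses one simultaneous round followed by adaptive posted prices. The lower bound is unconditional and allows any second phase with $2^{\sqrt m}$ communication. Thus, unless $n$ is bounded, a constant price of anarchy needs $\Omega(m)$ non-truthful bits, and $O(m)$ bits suffice.

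The barrier also applies to auctions that have no phases. If an auction with $2^{\sqrt m}$ communication always has a pure equilibrium in undominated strategies with a constant fraction of the optimal welfare, then some valuation has $2^{\Omega(m)}$ undominated strategies.
\end{abstract}

\section{Introduction}
A combinatorial auction divides $m$ items among $n$ bidders. Bidder $i$ privately values each bundle $S$ at $v_i(S)$, and the goal is a partition $S_1,\dots,S_n$ with large welfare $\sum_i v_i(S_i)$. We consider XOS valuations, which are maxima of additive functions. Without incentives, polynomial communication gives a $2$-approximation~\cite{DNS10}. With incentives, there are two established approaches.

The first asks for a truthful mechanism, so that each bidder has only one strategy to consider. Following \cite{AS19,AKS21}, the best known ratio is the $O(\log\log m)$ of Rubinstein and Singla~\cite{RS26}. The second gives up truthfulness and studies equilibria. Simultaneous second-price auctions always have an optimal pure equilibrium~\cite{CKS08}, and simultaneous first-price auctions have constant price of anarchy~\cite{FFGL13}. However, their bidders must choose among exponentially many bid vectors.

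Braverman, Mao and Weinberg~\cite{BMW16} proposed \emph{interpolation mechanisms} as a middle ground. Bidders first send a few strategic bits, and those bits select a truthful mechanism. If each bidder sends $O(\log m)$ bits in a single round, she has polynomially many strategies and can minimize regret over them efficiently. Such mechanisms are called \emph{a priori learnable}. Their motivating example was the single-bid auction of Devanur, Morgenstern, Syrgkanis and Weinberg~\cite{DMSW15}, whose price of anarchy is $O(\log m)$.

The central problem in both papers is whether this kind of strategic simplicity is compatible with a constant price of anarchy. The lower bounds of \cite{BMW16} cover second phases that use non-adaptive prices, are maximal-in-range, or are limited to value queries or polynomial time. That paper left open even the case of adaptive posted prices, and did not attempt an unconditional bound.

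\subsection{Our Results}
Logarithms are binary. For $B\ge1$, write
\[
\Phi(n,m,B)=\min\{n,\ \log\log(4+m/B)\}.
\]
Second phases are universally truthful throughout.

\paragraph{Interpolation Mechanisms.} With $b$ first-phase bits per bidder and polynomial communication, the best price of anarchy and the best price of stability are both $\Theta(\Phi(n,m,nb))$. Theorem~\ref{thm:upper} attains this bound at every coarse correlated equilibrium. Theorem~\ref{thm:lower} matches it for every solution concept. In fact the lower bound holds even if the first-phase bits are chosen by a benevolent adviser who knows all valuations.

\paragraph{A Priori Learnable Mechanisms.} Taking $b=\Theta(\log m)$ answers the question of \cite{BMW16}. A constant price of anarchy is possible exactly when $n=O(1)$ or $n=\Omega(m/\log m)$. In the worst case over $n$ the optimum is $\Theta(\log\log m)$, and this remains true with $m^{0.99}$ bits per bidder.

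\paragraph{Auctions of Any Format.} Theorem~\ref{thm:simple} drops the two-phase structure. If each valuation has at most $K$ undominated strategies, the price of stability of pure undominated equilibria is $\Omega(\Phi(n,m,n\log 2K))$. Roughgarden's barrier~\cite{Rou14} transfers the hardness of welfare maximization to the price of anarchy. Our barrier applies to the price of stability, in a setting where welfare is easy to approximate.

\paragraph{Relation to Earlier Work.} With an empty first phase, our lower bound matches \cite{RS26}. The published communication lower bounds that we know for universally truthful mechanisms are constants~\cite{AKSW20}. Polynomial bounds are known for deterministic mechanisms under the stronger requirement of dominant strategies~\cite{Qiu26}.

We use several existing ideas. Lemma~\ref{lem:tax} adapts Dobzinski's bound on taxation complexity~\cite{Dob16}. The union bound over first-phase transcripts is from \cite{BMW16}. Hiding one entry in an exponentially long random list is familiar from \cite{DNO14,AKSW20}. Our hard valuations punish a seller for using what she has learned, which is reminiscent of lower bounds in adaptive data analysis~\cite{HU14}. The upper bound combines the price learning of \cite{AS19,AKS21,RS26}, weighted-median search~\cite{EKS16}, the utility and revenue accounting of \cite{FGL15}, and the device of having agents report on one another~\cite{Mas99,AM92}.

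\subsection{Discussion and Future Work}
The definition in \cite{BMW16} also admits second phases that are only truthful in expectation. Our lower bound does not cover them. Similarly, Theorem~\ref{thm:simple} does not cover mixed equilibria, although Theorem~\ref{thm:lower} does. In both missing cases a bidder chooses among lotteries, whereas our proof has her choose a bundle.

The lower bounds extend to subadditive bidders, who include XOS bidders. The upper bound does not, and we prove no lower bound for submodular bidders. Finally, our mechanism relies on bidders learning about one another through repeated play. It shows that the trade-off is tight in the model of \cite{BMW16}, but gives no Bayesian guarantee.

\section{Preliminaries}
A \emph{valuation} is a maximum of additive functions whose coefficients are integers in $[0,m^3]$. We assume $m\ge4$. Utilities are quasi-linear, and $\OPT$ denotes the optimal welfare.

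A deterministic mechanism with communication $C$ is a protocol tree with at most $2^C$ leaves, each labeled by an allocation and payments. Bidder $i$ has a finite set $\mathcal S_i$ of strategies, each of which specifies her message at each of her nodes.

\begin{definition}
A mechanism is \emph{$K$-simple} if, for each bidder $i$ and valuation $v$, there is a list of $K$ strategies in $\mathcal S_i$ that contains a best response to every $s_{-i}\in\mathcal S_{-i}$.
\end{definition}

A mechanism that is truthful in ex-post equilibrium is $1$-simple, with $\mathcal S_i$ the set of prescribed strategies. A mechanism in which each valuation has at most $K$ undominated strategies is $K$-simple, with those strategies as the lists. A \emph{universally truthful} mechanism is a distribution over deterministic truthful ones.

\subsection{Interpolation Mechanisms}
In phase one of an interpolation mechanism, the bidders send at most $B$ bits in total. These bits and the designer's coins determine a deterministic truthful mechanism, which is run in phase two. As in \cite{BMW16}, bidders strategize in phase one and are truthful in phase two. The price of anarchy is the worst-case ratio of $\OPT$ to the expected welfare of the worst equilibrium. The price of stability uses the best equilibrium.

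\subsection{Connection to Menus}
A \emph{menu} is a function $p:2^{[m]}\to\mathbb R$. A bundle $S$ is \emph{near-optimal} for $v$ under $p$ if $v(S)-p(S)\ge v(X)-p(X)-1$ for all $X$.

\begin{lemma}\label{lem:tax}
Fix a bidder $i$ in a $K$-simple mechanism with communication $C$. One can assign a menu to each $s_{-i}$, using at most $2^{CK(m+1)}$ distinct menus, so that the following holds. For every valuation $v$ with $v([m])\le m^2$, every best response to $s_{-i}$ wins a bundle that is near-optimal under this menu.
\end{lemma}
\begin{proof}
Let $c(X)\le\infty$ be the least payment with which $i$ can win a superset of $X$ against $s_{-i}$. Put $q(X)=c(X)-c(\emptyset)$ and $Y=m^2+2$. The menu is $p(X)=\min\{\lceil q(X)\rceil,Y\}$. The bundle $S$ won by a best response maximizes $v-q$. This maximum is nonnegative, while bundles with $p(X)=Y$ have $v(X)-p(X)<0$. Hence $S$ is near-optimal.

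To count menus, let $w_0=0$, and for $1\le k\le m$ define the valuation
\[
w_k(S)=\max_{|X|=k}\bigl(2Y|S\cap X|+p(X)\cdot\mathbf 1[\min X\in S]\bigr).
\]
Its best utility against $s_{-i}$ is less than $2Yk+1-c(\emptyset)$. Indeed, a clause $X$ not contained in her bundle is worth at most $2Yk-Y$. A clause contained in it is worth $2Yk+p(X)<2Yk+q(X)+1$.

The \emph{signature} of $s_{-i}$ is the sequence of $K(m+1)$ leaves reached when the listed strategies of $w_0,\dots,w_m$ play against $s_{-i}$. Suppose that $s'_{-i}$, with its own $c',q',p'$ and $w'_k$, has the same signature. Leaves are rectangles, so the listed strategies of $w_k$ reach the same leaves against $s'_{-i}$ as against $s_{-i}$. Thus $w_k$ has the same best utility against both.

For $k=0$ this gives $c(\emptyset)=c'(\emptyset)$. For $|X|=k\ge1$ it gives $2Yk+p(X)-q'(X)<2Yk+1$, and so $p'(X)\ge p(X)$. By symmetry $p=p'$. The signature therefore determines the menu.
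\end{proof}

\section{Adaptive Posted-Price Mechanisms}
We begin with the upper bound. Its second phase allocates items by posted prices that adapt to the demands of earlier bidders. It also charges arbitrarily small fines, none of which is paid in equilibrium.

\begin{theorem}\label{thm:upper}
For every $b\ge1$ there is an interpolation mechanism with polynomial communication, whose first phase is one simultaneous round of at most $b$ bits per bidder, and whose price of anarchy at coarse correlated equilibria is $O(\Phi(n,m,nb))$.
\end{theorem}
\begin{proof}
A second-price auction for the grand bundle has ratio $n$. It remains to achieve $O(\log\log(4+m/B))$ for $B=nb$, and we may assume that $n\ge2$ and $m$ is large. Split the bidders into two teams of at least $n/3$ bidders each. We first show how to serve one team given $B/3$ bits of advice about it.

\emph{The advice.} The deterministic greedy protocol of \cite{DNS10} uses polynomial communication. It finds disjoint sets $O_i$ and integers $a_j\in[0,m^3]$, with $a_j=0$ outside $\bigcup_iO_i$, such that $v_i(S)\ge\sum_{j\in S}a_j$ for all $S\subseteq O_i$. Moreover $A=\sum_ja_j$ is at least half of the team's optimal welfare. Assume $A>0$.

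If $B<\sqrt m$, put $u=1$. Otherwise let $u$ be the power of two in $(A/4m,A/2m]$. For each item with $a_j\ge u$, put $\lambda_j=\lfloor\log(a_j/u)\rfloor$ and $\pi_j=2^{\lambda_j-1}u$. Then $\pi_j\le a_j/2$ and $\sum_j\pi_j\ge A/8$.

If $B<\sqrt m$, no advice is needed, because every $\lambda_j$ is below $\Lambda=\lfloor3\log m\rfloor+1$. Otherwise the advice consists of $u$ and the sets $\{j:\lambda_j\ge r\}$ for $\Lambda\le r\le\log 4m$. The $r$th set has at most $4m/2^r$ items, so the advice has $O(m\Lambda2^{-\Lambda}+\log m)$ bits. This is at most $B/3$ for a suitable $\Lambda\ge2$. In both cases $\Lambda=O(\log(2+m/B))$, and each item has at most $\Lambda$ known candidate prices, which include $\pi_j$ whenever it is defined.

\emph{The auction.} Put $t=5\lceil\log\Lambda\rceil$ and give every candidate weight $1$. Each bidder independently joins each of the rounds $1,\dots,t$ with probability $1/2t$, these events being exclusive, and joins no round with probability $1/2$.

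In each round all items are offered afresh, item $j$ at a weighted median $q_j$ of its candidates. The bidders of the round, in order of index, each take a demanded set of unsold items. If $j$ is sold, we halve the weights of its candidates that are at most $q_j$. Otherwise we halve those that are at least $q_j$. One uniformly random round is carried out, and the other rounds are only simulated. Every bidder either faces prices that she cannot affect or receives nothing. So the auction is universally truthful for any advice string, with malformed strings read as a fixed default.

Now suppose the advice is correct. The total weight of an item's candidates shrinks by a factor of at least $3/4$ per round. So in any run, $\pi_j$ is halved at least $t\log(4/3)-\log\Lambda\ge t/5$ times.

For $j\in O_i$, consider the run without bidder $i$. Let $x_{jr}$ be the probability that in round $r$ of this run, $j$ is sold and $q_j\ge\pi_j$. Let $y_{jr}$ be the probability that it is unsold and $q_j\le\pi_j$. Then $\sum_r(x_{jr}+y_{jr})\ge t/5$.

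With probability $1/2$, bidder $i$ joins no round, so the expected revenue from $j$ in round $r$ is at least $\pi_jx_{jr}/2$. With probability $1/2t$ she joins round $r$, and until her turn the run is the same as without her. She can then buy all items of $O_i$ counted by $y_{jr}$, gaining at least $\pi_j$ from each. The expected welfare, summed over all rounds, is therefore at least $\frac1{2t}\cdot\frac t5\sum_j\pi_j$. A random round has expected welfare at least $A/80t$.

\emph{The first phase.} Each team's messages spell the advice about the other team, with each bit assigned to one member. In phase two a random team is served, using the other team's messages. The unserved team receives nothing and pays nothing. It runs the greedy protocol, which determines the correct advice about it. Each member of the served team is fined $\varepsilon>0$ for each bit of that advice that she got wrong.

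A bidder's fine does not depend on her phase-two reports, so phase two remains universally truthful. Her phase-one message affects her own utility only through the fine. The correct message is therefore strictly better than any other, whatever the others send, and every coarse correlated equilibrium uses it with probability one. The two teams' optima sum to at least $\OPT$, so the price of anarchy is at most $320t=O(\log\log(4+m/B))$.
\end{proof}

The fine is a sum over bits. A bidder can therefore minimize regret efficiently, one bit at a time, even when $b$ is large.

\section{Arbitrary Truthful Mechanisms}\label{sec:lower}
Both lower bounds come from one statement about menus. A \emph{pricing rule} assigns to each bidder $i$ a menu that depends only on $v_{-i}$. It \emph{supports} an allocation if every bidder's bundle is near-optimal under her menu. The following theorem is proved in Appendix~\ref{app}.

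\begin{theorem}\label{thm:core}
There is a constant $c$ such that, whenever $n\ge c$, $B\ge1$ and $m\ge B\cdot2^{2^{cn}}$, there is a distribution over profiles of $n$ valuations, each with $v_i([m])\le m^2$, with the following property. Fix any $2^B$ pricing rules, each using at most $2^{2^B}$ distinct menus per bidder. With probability at least $1-1/n$, every allocation supported by any of the rules has welfare at most $23\,\OPT/n$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Consider an interpolation mechanism with at most $B$ first-phase bits, where $B\ge1$, and second-phase communication at most $2^{\sqrt m}$. On some profile its expected welfare is $O(\OPT/\Phi(n,m,B))$, however the first phase is played.
\end{theorem}
\begin{proof}
We may assume that $\Phi$ exceeds a large constant. Put $B'=\lceil B+3\sqrt m\,\rceil$, so that $m/B'\ge\sqrt{m/B}/5$. Then
\[
n_0=\min\{n,\lfloor c^{-1}\log\log(m/B')\rfloor\}=\Omega(\Phi(n,m,B)).
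\]
Draw $n_0$ valuations from Theorem~\ref{thm:core} with parameter $B'$, and give the other bidders the zero valuation.

Fix the designer's coins. Each of the at most $2^B$ transcripts selects a deterministic truthful mechanism. By Lemma~\ref{lem:tax}, its allocations are supported by a pricing rule with at most $2^{2^{B'}}$ menus per bidder. So even for the best transcript, the ratio of welfare to $\OPT$ has expectation at most $24/n_0$ over the profile. Averaging over the coins gives the required profile.
\end{proof}

\begin{corollary}
With $b\ge1$ first-phase bits per bidder and polynomial communication, the optimal price of anarchy and the optimal price of stability are $\Theta(\Phi(n,m,nb))$, for Nash, correlated and coarse correlated equilibria. In particular, no a priori learnable mechanism achieves $o(\log\log m)$ for all $n$.
\end{corollary}

\section{Mechanisms with Few Undominated Strategies}
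In a $K$-simple mechanism, call a pure Nash equilibrium \emph{listed} if every bidder plays a strategy from her list.

\begin{theorem}\label{thm:simple}
Suppose that a $K$-simple mechanism with communication at most $2^{\sqrt m}$ has, on every profile, a listed equilibrium with welfare at least $\OPT/\alpha$. Then $\alpha=\Omega(\Phi(n,m,n\log2K))$. The same holds for expected welfare under a distribution over such mechanisms, even if the equilibrium may depend on the mechanism drawn.
\end{theorem}
\begin{proof}
Put $B=n\log2K$. Fix a position in each bidder's list, which can be done in $K^n\le2^B$ ways. Then $s_{-i}$ is a function of $v_{-i}$, so Lemma~\ref{lem:tax} gives a pricing rule. This rule supports the outcome whenever the chosen strategies form an equilibrium. It uses at most $2^{CK(m+1)}\le2^{2^{B'}}$ menus per bidder, where $B'=\lceil B+3\sqrt m\,\rceil$. Now argue as for Theorem~\ref{thm:lower}.
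\end{proof}

\begin{corollary}
Fix $\alpha$. If an auction with communication $2^{\sqrt m}$ has, for every $n$ and every profile, a pure equilibrium in undominated strategies with welfare at least $\OPT/\alpha$, then some valuation has $2^{\Omega_\alpha(m)}$ undominated strategies.
\end{corollary}

To see this, take $n$ to be a large constant multiple of $\alpha$. The randomized form of Theorem~\ref{thm:simple} is tight, because the mechanism of Theorem~\ref{thm:upper} is $2^b$-simple once its coins are fixed.

\appendix
\section{Omitted Proofs from Section~\ref{sec:lower}}\label{app}
This appendix proves Theorem~\ref{thm:core}.

\medskip\noindent\textbf{Proof overview:} Each item carries a hidden word whose letters are sets of bidders. Almost all of a bidder's value comes from items that she owns, and long words are rare and valuable. She also has tiny values for some other items, including neutral items that nobody owns. Her menu can depend on letters that do not contain her, but essentially on no others.

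To serve her while keeping her away from the neutral items, the menu must treat items differently according to some letter $T$. Her valuation detects this and switches on a demand for items carrying $T\cup\{i\}$, a letter that the menu cannot see. So she takes neutral items at a constant fraction of the rate at which she gets her own. Each neutral item is allocated at most once, so these rates sum to $O(1)$ over all bidders.

\subsection{Notation and the Hard Distribution}
\paragraph{Parameters.} Let $n$ be large, and put
\[
Z=2^{n+4},\quad E=n2^nZ,\quad L=2ZE,\quad \eta=\frac1{200nZ},\quad g=\frac{10}{\eta^2},\quad Q=Z^L,\quad\theta=Q^{10}.
\]
Each of $n,Z,L,g$ is $Q^{o(1)}$. The letter $M$ denotes a quantity of size at most $2^{2^{O(n)}}$, independent of $m$ and $B$, which may change from line to line. For an integer $N$ chosen below and $0\le\ell\le L$, put
\[
N_\ell=N\theta^{L-\ell},\qquad t_\ell=\theta^\ell Z^{L-\ell},\qquad W=gN\theta^LQ.
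\]
The sequence $t_\ell$ is increasing, and $gZ^\ell N_\ell t_\ell=W$ for every $\ell$.

\paragraph{Words.} The alphabet $\Sigma$ has $Z$ letters. They are the nonempty subsets of $[n]$ together with blanks, one of which is called $\bot$. A letter is \emph{$i$-visible} if it is a set that does not contain $i$. The \emph{$i$-view} of a word $x$ is the set of pairs $(p,x_p)$ with $x_p$ $i$-visible. It does not record the length of $x$.

Cut the positions $1,\dots,L$ into $E$ consecutive \emph{epochs} of length $2Z$. A \emph{tier} is a position in the first half of an epoch, so there are $ZE$ tiers.

\paragraph{Slots.} We define the valuations on $m$ \emph{slots}, and transfer them to the items by an independent, uniformly random bijection $\sigma$. Slots come in \emph{groups} of $g$ slots that share a word. There are three kinds of groups.
\begin{enumerate}
\item For each bidder $i$, tier $a$ and word $x\in\Sigma^a$, there are $N_a$ \emph{main} groups with owner $i$, tier $a$ and word $x$.
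\item A \emph{test} is a tuple $d=(i,a,x,T)$, where $a$ is a tier, $x\in\Sigma^{\ell-1}$ with $a<\ell\le a+Z$, and $T$ is $i$-visible. Its \emph{length} is $\ell$ and its \emph{margin} is $\ell-a$. It has a family $P_d$ of $N_\ell$ pairs of groups, all with owner $i$ and tier $a$. An independent uniform \emph{key} $\kappa_d\in\{1,2\}^{N_\ell}$ selects one group from each pair. The selected group has word $xT$, and the other has word $x\bot$.
\item For each word of length between $1$ and $L$, there are $N$ \emph{neutral} groups with that word and no owner.
\end{enumerate}
Take $N$ as large as $m$ permits. Leftover slots have no owner and the empty word. Direct counting shows that there are at most $Q^2$ tests, that at most $Q^2N_p$ slots have words of length at least $p$, and that $m\le Q^2N_0$. In particular $N\ge m/M$. By choosing $c$ large, we can therefore make $N/B$ exceed any of the quantities $M$ below.

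\paragraph{Claims.} Let $d=(i,a,x,T)$ have length $\ell$ and margin $\mu$. Its \emph{claim} $X_d$ is the following additive function. Take a slot not owned by $i$, and let $p$ be the last position after $\ell$ at which its word has the letter $T\cup\{i\}$. The slot is worth $g\,t_{p-\mu-1}$. Slots with no such position, and slots owned by $i$, are worth zero. The \emph{basic claim} $X_i$ is defined in the same way, with letter $\{i\}$ and $\ell=\mu=0$.

Since $N_pt_{p-\mu-1}\le N\theta^{L-\mu-1}Q$ and $N_\ell t_a\ge N\theta^{L-\mu}$, the total values of the claims satisfy
\begin{equation}\label{eq:claim}
X_d(\text{all slots})\le Q^{-6}N_\ell t_a,\qquad X_i(\text{all slots})\le Q^{-6}W.
\end{equation}

Let $\mathcal X_d$ contain every function obtained from a possible $X_d$, for any keys, by permuting the slots not owned by $i$. All its members obey \eqref{eq:claim} and vanish on $i$'s slots. Each is specified by at most $s=Q^2N_\ell/\theta$ slots and a position for each of them. Hence
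\begin{equation}\label{eq:rows}
\log|\mathcal X_d|\le s\log(emL/s)\le Q^{-7}N_\ell .
\end{equation}

\paragraph{Tables.} Put $R=2^{\lfloor Q^{-7}N\rfloor}$. The \emph{table} of $d$ has one row for each $X\in\mathcal X_d$. Each row is filled with $R$ independent uniform strings from $\{1,2\}^{N_\ell}$. Then one uniformly random position in row $X_d$ is overwritten with $\kappa_d$. An \emph{entry} is a pair $(X,\kappa)$ with $\kappa$ in row $X$. The entry $(X_d,\kappa_d)$ just written is called \emph{planted}.

\paragraph{Valuations.} Given a set $S$ of slots, let $z(G)=|S\cap G|/g$ for a group $G$. For a family of groups, its \emph{rate} $z(\cdot)$ is the average of $z(G)$ over the family. Let $P_d^\kappa$ be the groups of $P_d$ selected by the string $\kappa$. Put $w_d(\emptyset)=0$. For nonempty $S$, let $w_d(S)$ be the largest of the following options:
\begin{align*}
&N_\ell t_a\,\bigl(z(P_d)+8\eta\bigr)&&\text{(the default)},\\
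&N_\ell t_a\max\{z(P_d^\kappa),\,z(P_d\setminus P_d^\kappa)\}+X(S)&&\text{(one for each entry $(X,\kappa)$)}.
\end{align*}
With $\varphi(z)=z-z^2/4$ and $a(G)$ the tier of $G$, define
\[
v_i(S)=\sum_{G\text{ owned by }i}g\,t_{a(G)}\,\varphi(z(G))\;+\;X_i(S)\;+\sum_{\text{tests $d$ of }i}w_d(S).
\]
The group terms are monotone submodular, the default is additive plus unit-demand, and XOS functions are closed under sums and maxima. So $v_i$ is XOS. After multiplication by $4g$ it has integer clauses and total value at most $MN\le m^2$. We work with the unscaled $v_i$, which only shrinks the slack in near-optimality.

We record three consequences of the definition.
\begin{itemize}
\item Replacing one slot of $S$ by another changes $v_i(S)$ by at most $M$.
\item Giving everyone her main groups shows that $\OPT\ge\frac34nZEW$.
\item A test and its groups contribute at most $4W/\theta$. So by \eqref{eq:claim}, everything other than the main groups contributes at most $W/n$ to $v_i(S)$.
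\end{itemize}

\paragraph{Blocks and exchanges.} Once the keys are drawn, split the groups into \emph{blocks} of $N$ groups that share their owner, tier and word. Each nonempty word has one neutral block. An \emph{exchange} for bidder $i$ is a permutation $\pi$ of slots of one of two kinds.
\begin{enumerate}
\item[(A)] Take two blocks of $i$, possibly equal, with the same tier and $i$-view. Permute the slots of their union uniformly at random.
\item[(B)] Take a block of $i$ and a neutral block with the same $i$-view. Swap them by a fixed bijection.
\end{enumerate}
There are at most $M$ exchanges.

\subsection{Proof}
We first show that no exchange is noticeably profitable. The bound on the number of menus is used only in the next lemma.

Fix a bidder $i$ and a pricing rule, and let $p$ be her menu. Call a test of another bidder \emph{closed} if its letter contains $i$. Let $p^\circ$ be her menu when the overwriting step is skipped in every closed test.

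\begin{lemma}\label{lem:hide}
The laws of $(\sigma,\text{keys},\text{tables of }i,p)$ and $(\sigma,\text{keys},\text{tables of }i,p^\circ)$ are within total variation distance $Q^2\sqrt{2^B/R}$.
\end{lemma}
\begin{proof}
The tables of $i$ are generated from the keys with fresh randomness, so we may omit them. Remove the overwriting from the closed tests one at a time, in order of nondecreasing length. Consider the step for a test $d$ with length $\ell$ and letter $T\ni i$.

The key $\kappa_d$ determines only whether certain groups have $T$ or $\bot$ at position $\ell$. The closed tests that are still planted, including $d$, have length at least $\ell$, so their claims depend only on later positions. The other tests of bidders $k\ne i$, and their basic claims, involve only letters that do not contain $i$. So $\kappa_d$ affects none of these claims.

Condition on $\sigma$, on all other keys, and on all other current tables of bidders $k\ne i$. Then $\kappa_d$ is still uniform, the row $X_d$ is fixed, and the menu is a function of the table of $d$. That table is uniformly distributed whether or not it is overwritten. With overwriting, $\kappa_d$ is the $J$th string of row $X_d$, where $J$ is uniform and independent of the table. The $R$ strings of the row are independent, so
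\[
I(\kappa_d;\text{menu})\le I(\kappa_d;\text{menu}\mid J)\le H(\text{menu})/R\le2^B/R.
\]
Without overwriting, the key and the menu have the same marginal laws as before and are independent. By Pinsker's inequality, this step moves the joint law by at most $\sqrt{2^B/R}$. There are at most $Q^2$ steps.
\end{proof}

From now on we identify items with slots through $\sigma$.

\begin{lemma}\label{lem:regular}
With probability at least $1-1/n$, both of the following hold.
\begin{enumerate}
\item[(a)] In every table, each non-planted string agrees with the key on a fraction of coordinates within $\frac12\pm\eta$.
\item[(b)] For every rule, bidder $i$, bundle $S$ that is near-optimal under her menu, and exchange $\pi$ for $i$,
\[
\E_\pi\,v_i(\pi S)\le v_i(S)+2N/Q.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:rows}, a table of length $\ell$ has at most $2^{2Q^{-7}N_\ell}$ entries. By Hoeffding's inequality, each non-planted string violates (a) with probability at most $2e^{-2\eta^2N_\ell}$. So (a) fails with probability at most $Me^{-N/M}$.

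For (b), fix a rule, a bidder $i$ and an exchange, and first use the menu $p^\circ$. Call a slot \emph{free} if it is not owned by a bidder other than $i$. Condition on:
\begin{itemize}
\item all keys and the tables of $i$;
\item the restriction of $\sigma$ to the slots that are not free;
\item for each $i$-view, the image under $\sigma$ of the set of free slots with that view.
\end{itemize}
This information determines the law of the other valuations, as functions on items, when closed tests are not overwritten. Indeed, on items, the index set of a table depends only on which items its bidder owns. Each basic claim and each planted claim of another bidder depends on a free slot only through its $i$-view.

We may therefore also condition on $p^\circ$, and $\sigma$ remains a uniformly random bijection within each class of free slots having the same view. Regard $v_i$ as a fixed function on slots, and put
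\[
F(\sigma)=\max_{S\subseteq[m]}\bigl(v_i(\sigma^{-1}S)-p^\circ(S)\bigr),\qquad D(\sigma)=\E_\pi F(\sigma\pi^{-1})-F(\sigma).
\]
An exchange preserves the classes, so $D$ has mean zero. Transposing two values of $\sigma$ changes $D$ by at most $M$. Azuma's inequality, applied to the martingale that reveals $\sigma$ one slot at a time, gives
\[
\Pr[D>N/Q]\le\exp(-N^2/mM)\le e^{-N/M}.
\]
By Lemma~\ref{lem:hide}, the same holds for the true menu $p$ with an additional error of $Q^2\sqrt{2^B/R}$. Take a union bound over the $2^B$ rules, the bidders and the exchanges. As $N/B$ is large enough, the total failure probability, including that of (a), is at most $1/n$.

Finally, suppose $D\le N/Q$ and $S$ is near-optimal. Then
\[
\E_\pi v_i(\pi S)-p(S)\le\E_\pi F(\sigma\pi^{-1})\le F(\sigma)+N/Q\le v_i(S)-p(S)+1+N/Q,
\]
and $1\le N/Q$.
\end{proof}

Fix a profile that satisfies Lemma~\ref{lem:regular}, a bidder $i$, and a nonempty bundle $S$ that is near-optimal for her under one of the rules. All rates now refer to $S$.

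Let $a$ be a tier and $x$ a word with $a\le|x|\le a+Z$. Bidder $i$ has a block of tier $a$ with the same $i$-view as $x$. If the last $i$-visible letter of $x$ is at a position $p>a$, take a block with word $x_{\le p}$ from the test $(i,a,x_{<p},x_p)$. Otherwise take a main block with word $x_{\le a}$. Fix one such \emph{reference block} for each tier and view, and let $r_a(x)$ be its rate. Let $\rho(x)$ be the rate of the neutral block with word $x$.

\begin{lemma}\label{lem:even}
In every block of $i$ with tier $a$ and word $x$, the average of $|z(G)-r_a(x)|$ over its groups $G$ is at most $2\eta$.
\end{lemma}
\begin{proof}
Apply exchange (A) to this block and its reference block. Let $\bar z$ and $V$ be the mean and variance of $z(G)$ over their groups. After the exchange, the rate of each of these groups has mean $\bar z$ and variance at most $1/4g$. So in expectation the group terms gain at least $t_a(V/4-1/16g)$ per permuted slot.

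Claims vanish on these slots, and $|S|$ is unchanged. So the test terms together lose at most $t_a/g$ per permuted slot. At least $N$ slots are permuted and $t_a\ge1$, so Lemma~\ref{lem:regular}(b) gives
\[
V\le4(1/g+1/16g+2/Q)\le5/g.
\]
On each of the two blocks, the average of $|z(G)-\bar z|$ is therefore at most $\sqrt{10/g}=\eta$. In particular $|r_a(x)-\bar z|\le\eta$, and the lemma follows.
\end{proof}

Say that the test $(i,a,x,T)$ \emph{fires} if $|r_a(xT)-r_a(x)|\ge24\eta$. Note that $r_a(x)=r_a(x\bot)$.

\begin{lemma}\label{lem:fire}
For every test $d$ of $i$, the value $w_d(S)$ is attained by the default or by the planted entry. If $d$ fires, it is attained by the planted entry.
\end{lemma}
\begin{proof}
Let $r=r_a(xT)$, $r'=r_a(x\bot)$ and $\bar r=(r+r')/2$, and measure the options in units of $N_\ell t_a$. By Lemma~\ref{lem:even}, the default lies between $\bar r+6\eta$ and $\bar r+10\eta$.

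By Lemma~\ref{lem:regular}(a), a non-planted string selects a group with word $xT$ from a $\frac12\pm\eta$ fraction of the pairs, and so does its complement. By Lemma~\ref{lem:even}, the selected groups then have rate at most $\bar r+\eta+4\eta$. The entry's claim adds at most $Q^{-6}\le\eta$ by \eqref{eq:claim}. So no such entry exceeds the default.

The planted entry is worth at least $\max\{r,r'\}-2\eta$. If $d$ fires, this is at least $\bar r+10\eta$.
\end{proof}

\begin{lemma}\label{lem:neutral}
Let $a$ be a tier and $a<|x|\le a+Z$. Suppose that $X_i$, or the claim of some firing test of $i$, values the neutral slots with word $x$ at $gt_a$ or more. Then $\rho(x)\ge r_a(x)-\eta$.
\end{lemma}
\begin{proof}
For each test choose an option that attains $w_d(S)$, as in Lemma~\ref{lem:fire}, taking the planted entry if the test fires. The chosen claims and $X_i$ together give every neutral slot with word $x$ the same value $u\ge gt_a$.

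Apply exchange (B) to this neutral block and the reference block for $(a,x)$, and evaluate $\pi S$ with the chosen options. The claims gain exactly $gNu\,(r_a(x)-\rho(x))$. The group terms lose at most $\frac34gNt_a$, and the remaining parts of the options lose at most $Nt_a$. By Lemma~\ref{lem:regular}(b), $u\,(r_a(x)-\rho(x))\le t_a$. Hence $r_a(x)-\rho(x)\le1/g\le\eta$.
\end{proof}

Let $\bar r_a$ be the average of $r_a(x)$ over $x\in\Sigma^a$. Let $\bar\rho_\ell$ be the average of $\rho(x)$ over $x\in\Sigma^\ell$.

\begin{lemma}\label{lem:sum}
$\displaystyle\sum_{\text{tiers }a}\bar r_a\le7\sum_{\ell=1}^L\bar\rho_\ell+\frac{2ZE}n$.
\end{lemma}
\begin{proof}
For an $i$-visible letter $T$ and $0\le e\le E$, let $\mu_e(T)$ be the least margin of a firing test of $i$ with letter $T$ whose tier lies in the first $e$ epochs. Put $\mu_e(T)=Z+1$ if there is no such test. Call epoch $e$ \emph{stable} if $\mu_e=\mu_{e-1}$. Each $\mu_e(T)$ is nonincreasing in $e$ and lies in $\{1,\dots,Z+1\}$. So at most $2^nZ=E/n$ epochs are unstable, and their tiers contribute at most $ZE/n$ to the left side.

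Fix a stable epoch $e$. Write $\mu=\mu_e$ and put $\mu(\emptyset)=0$. At \emph{offset} $j\ge1$, call the letter $T\cup\{i\}$ \emph{good} if $\mu(T)<j$, allowing $T=\emptyset$. Call an $i$-visible letter $T$ \emph{bad} if $\mu(T)\le j$. If $G_j$ is the number of good letters at offset $j$, then $1\le G_j\le Z/32$, and the number of bad letters is $G_{j+1}-1$. No letter is both good and bad.

Let $h\le Z$ be the least integer with $\sum_{j\le h}G_j\ge Z/4$. Then $\sum_{j\le h}G_{j+1}\le5Z/16$. Call a word $y\in\Sigma^h$ \emph{useful} if some $y_j$ is good at offset $j$ and no $y_j$ is bad at offset $j$. A uniform $y$ has no bad letter with probability at least $11/16$. Conditioning on this only raises the probability that each letter is good. So $y$ is useful with probability at least $\frac{11}{16}(1-e^{-1/4})\ge\frac17$.

Let $a$ be a tier of epoch $e$, let $x\in\Sigma^a$, and let $y$ be useful. We make two observations.

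First, suppose $y_j$ is $i$-visible. It is not bad, so $j<\mu(y_j)$, and the test $(i,a,xy_{<j},y_j)$, whose margin is $j$, does not fire. Appending $y_j$ thus changes $r_a$ by less than $24\eta$. Appending any other letter leaves the view, and hence $r_a$, unchanged. So $r_a(xy)\ge r_a(x)-24\eta Z$.

Second, let $y_j=T\cup\{i\}$ be good. If $T=\emptyset$, then $X_i$ values the neutral slots with word $xy$ at $gt_{a+j-1}\ge gt_a$ or more. Otherwise, by stability, a test with letter $T$ and margin $\mu(T)<j$ fires in an earlier epoch. Its length is less than $a$, so its claim values these slots at $gt_{a+j-\mu(T)-1}\ge gt_a$ or more. In either case Lemma~\ref{lem:neutral} applies.

Together these give $\rho(xy)\ge r_a(x)-25\eta Z$. Averaging over $x$ and $y$,
\[
\bar r_a\le7\bar\rho_{a+h}+175\eta Z\le7\bar\rho_{a+h}+1/n.
\]
The offset $h$ depends only on the epoch, and $a+h$ lies in the same epoch as $a$. So the positions $a+h$ are distinct over all tiers of stable epochs. Summing proves the lemma.
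\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Take a profile that satisfies Lemma~\ref{lem:regular}, and an allocation $S_1,\dots,S_n$ supported by one of the rules. Use a superscript $i$ for the rates of $S_i$, all of which are zero if $S_i$ is empty.

The bundles are disjoint, so $\sum_i\rho^i(x)\le1$ for every word $x$. Summing Lemma~\ref{lem:sum} over the bidders gives
\[
\sum_i\sum_a\bar r^{\,i}_a\le7L+2ZE=16ZE.
\]
By Lemma~\ref{lem:even} and $\varphi(z)\le z$, the main groups of tier $a$ contribute at most $W(\bar r^{\,i}_a+2\eta)$ to $v_i(S_i)$. Everything else contributes at most $W/n$. The welfare is therefore at most
\[
(16+2\eta n)ZEW+W\le17ZEW.
\]
Since $\OPT\ge\frac34nZEW$, this is at most $23\,\OPT/n$.
\end{proof}

\end{document}
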